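\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BK}{\mathbb K}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CY}{\mathcal Y}
\newcommand{\Ah}{\widehat A}
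\newcommand{\Td}{\mathrm{Td}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\divi}{\mathrm{div}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[Birational invariance of harmonic spinors]{Harmonic spinors and birational invariance via the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two birational complex projective manifolds which are both spin have the same $\Ah$-genus and, for K\"ahler metrics and matching spin structures, the same number of harmonic spinors. More generally, the cohomology of a fractional power $K^t$ of the canonical bundle, with $0<t<1$, is a birational invariant among the manifolds on which such a power exists. We first show that fractional powers on different non-uniruled models correspond canonically, and then follow them through the singular models of a minimal model program. We deduce that the Todd genus and the $\Ah$-genus span the birationally invariant Chern numbers of spin manifolds. In the non-uniruled case we refine the result to an equality in the connective real $K$-homology of the fundamental group. It follows that the existence of a metric of positive scalar curvature, and the Yamabe invariant when it is not positive, are birational invariants of such manifolds.
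\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec: intro}

A spin structure on a complex projective manifold $X$ of dimension $n$ is the same thing as a theta characteristic, that is, a line bundle $\kappa$ with $\kappa^{\otimes 2}\simeq K_X$ \cite{Ati71,Hit74}. When one exists, the Dirac operator attaches to $X$ several invariants whose origin lies outside of algebraic geometry:
\begin{enumerate}
\item Analytic invariants, namely the spaces of harmonic spinors. Hitchin \cite{Hit74} showed that for any K\"ahler metric these are the groups
\[H^i(X,\kappa),\qquad 0\leq i\leq n.\]
\item Topological invariants, starting with the index $\Ah(X)=\chi(X,\kappa)$. The finest one we consider is the image of the fundamental class in $\ko_{2n}(B\pi_1(X))$.
\item Riemannian invariants, namely the existence of a metric of positive scalar curvature and the Yamabe invariant $\CY(X)$. Surgery theory relates these to (2).
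\end{enumerate}

Since $\kappa$ sits halfway between $\CO_X$ and $K_X$, whose cohomology groups are birational invariants, one may ask whether birational spin manifolds have the same invariants. To our knowledge this has remained open since \cite{Hit74}, even for the number $\Ah(X)$.

Some cases are understood. A spin surface has no $(-1)$-curves, so two birational spin surfaces are isomorphic or ruled; for surfaces the Yamabe invariant was studied in depth by LeBrun \cite{LeB99}. In any dimension, the groups $H^i(X,\kappa)$ are unchanged by a single blow-up between spin manifolds, a computation which we believe goes back to \cite{Hit74}. H\"ohn \cite{Hoh91} proved that such a blow-up even preserves the elliptic genus of level $2$. Elliptic genera are also preserved by flops and by $K$-equivalences \cite{Tot00,BL03}.

These results do not add up to the general case. The weak factorization theorem \cite{AKMW02} decomposes a birational map into blow-ups and blow-downs, but the intermediate manifolds are usually not spin, and this cannot be avoided (Example \ref{ex: quadric}). It is not even clear how to compare the spin structures at the two ends.

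In this paper we answer the question for harmonic spinors and for the $\Ah$-genus in all dimensions, and for the remaining invariants when $X$ is not uniruled. We never blow up $\kappa$. Instead we contract both manifolds to a common singular model, and we show that nothing changes at any wall of the minimal model program. The tools are standard, the main one being \cite{BCHM10}.

\subsection{Summary of results}
Throughout, $X$ and $X'$ are birational complex projective manifolds of dimension $n$. Most of our arguments apply to arbitrary roots of the canonical bundle. For $t\in\BQ$ we set
\[\Pic_t(X)=\{L\in\Pic(X)\colon L^{\otimes m}\simeq K_X^{\otimes tm}\text{ for some }m\geq1\text{ with }tm\in\BZ\}.\]

\subsubsection{Matching the roots}
A theta characteristic can be described by a rational $n$-form whose divisor is even. There is no formal reason for this divisor to remain even on another spin model, and for rational varieties it need not (Example \ref{ex: cremona}). Our first result says that only uniruled varieties cause this problem.

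\begin{thm}[=Theorem \ref{thm: matching}]
Suppose that $X$ is not uniruled and that $\Pic_t(X)$ and $\Pic_t(X')$ are both non-empty. Then a birational map $X\dashrightarrow X'$ induces a canonical bijection
\[\Pic_t(X)\to\Pic_t(X'),\qquad L\mapsto L'.\]
If $X$ and $X'$ are spin, it restricts to a bijection between their spin structures.
\end{thm}

\subsubsection{Invariance of cohomology}
The following is our main theorem.

\begin{thm}[=Theorem \ref{thm: cohomology}]\label{thm: B}
Let $0<t<1$, suppose that $\Pic_t(X')\neq\emptyset$, and let $L\in\Pic_t(X)$. If $X$ is not uniruled then
\[H^i(X,L)\simeq H^i(X',L')\quad\text{for all }i.\]
If $X$ is uniruled then $H^i(X,L)=0$ for all $i$.
\end{thm}

\begin{corollary}\label{cor: Ahat}
If $X$ and $X'$ are spin then $\Ah(X)=\Ah(X')$. For K\"ahler metrics and corresponding spin structures (arbitrary ones in the uniruled case), $X$ and $X'$ have the same number of harmonic spinors of each chirality.
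\end{corollary}

\begin{example}\label{ex: quadric}
Let $f\colon\widetilde X\to X$ be the blow-up of a spin manifold along a submanifold of codimension $c$, with exceptional divisor $E$. Then $\widetilde X$ is spin exactly when $c$ is odd, and in that case
\[\widetilde\kappa=f^*\kappa\otimes\CO\big(\tfrac{c-1}2E\big).\]
Since $Rf_*\CO(jE)=\CO_X$ for $0\leq j\leq c-1$, the cohomology is unchanged.

A blow-up of odd codimension also preserves the signature. The quadric $Q^4$ and the product $\BP^1\times\BP^3$ are both rational and spin, but their signatures are $2$ and $0$. So they are not connected by blow-ups and blow-downs through spin manifolds.
\end{example}

\subsubsection{Chern numbers}
The example shows that the signature, and hence the elliptic genus of level $2$, is not a birational invariant of spin manifolds. In fact Corollary \ref{cor: Ahat} provides the only new invariant among Chern numbers.

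\begin{thm}[=Theorem \ref{thm: chern}]
A rational linear combination of Chern numbers takes the same value on any two birational spin projective $n$-folds if and only if it is a linear combination of the Todd genus and the $\Ah$-genus.
\end{thm}

\subsubsection{Real $K$-homology and scalar curvature}
The sheaves appearing in the proof of Theorem \ref{thm: B} are self-dual when $L$ is a theta characteristic. Keeping track of the duality gives a finer statement. We identify $\pi=\pi_1(X)$ with $\pi_1(X')$ by the birational map and let $u,u'$ be the classifying maps.

\begin{thm}[=Theorem \ref{thm: ko}, Corollary \ref{cor: yamabe}]
Suppose that $X$ and $X'$ are spin and not uniruled, and let $\kappa,\kappa'$ be corresponding spin structures. Then
\[u_*[X,\kappa]=u'_*[X',\kappa']\quad\text{in }\ko_{2n}(B\pi).\]
Consequently, $X$ carries a Riemannian metric of positive scalar curvature if and only if $X'$ does. If they do not, then $\CY(X)=\CY(X')$.
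\end{thm}

In particular the higher $\Ah$-genera and the Rosenberg index agree, with no assumption on $\pi$. Both manifolds have to be spin. If $X$ is simply connected and spin, with $n\geq4$ even and $\Ah(X)\neq0$, then $X$ has no metric of positive scalar curvature, while its blow-up at a point has one by \cite{GL80}.

\subsection{Analogy with the Todd genus}\label{subsec: todd}
It is useful to compare with the endpoint $t=0$. If $p\colon W\to X$ is a birational morphism of projective manifolds then $Rp_*\CO_W=\CO_X$, so a common resolution identifies the cohomology of $\CO_X$ and $\CO_{X'}$. The multiples of the Todd genus are the only birationally invariant Chern numbers, see \cite{Ros08}. Rosenberg \cite{Ros08} conjectured that the higher Todd genera are birational invariants too, and Block--Weinberger \cite{BW06} proved this using the Riemann--Roch theorem of Baum--Fulton--MacPherson \cite{BFM79}.

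Theorems B, C and D are the counterparts of these three facts. The difference is that a common resolution has no theta characteristic in general. On the other hand, a theta characteristic can always be pushed forward as a Weil divisor, so we look for a model lying below $X$ and $X'$. Divisibility of the canonical class has been combined with the minimal model program before, by Schreieder--Tasin \cite{ST19} for spin threefolds. In their setting the birational steps are blow-downs to smooth points. In higher dimension we have to allow flips and singularities.

\subsection{Conjectures and future directions}
Our proofs use projectivity through \cite{BCHM10}. We expect the same statements for compact K\"ahler manifolds. We do not know whether they hold for Moishezon manifolds. It would also be interesting to find the analogue of Theorem C for manifolds whose canonical class is divisible by a fixed $N>2$.

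Theorem D suggests bounding the Yamabe invariant by birational data.

\begin{conjecture}\label{conj: yamabe}
Every projective manifold $X$ of dimension $n$ satisfies
\[\CY(X)\geq-4\pi n\left(\frac{\vol(K_X)}{n!}\right)^{1/n}.\]
\end{conjecture}

For surfaces of general type equality holds \cite{LeB99}. We prove the inequality for spin manifolds with a smooth minimal model in Corollary \ref{cor: volume}, and we leave the general case open.

\subsection{Notation and conventions}
Varieties are irreducible and defined over $\BC$, and topological invariants refer to the classical topology. We follow \cite{KM98} for singularities of pairs; boundaries are effective $\BQ$-divisors. For an integral Weil divisor $D$ on a normal variety, $\CO(D)$ is the associated reflexive subsheaf of the function field. A projective manifold is uniruled if and only if its canonical class is not pseudo-effective \cite{BDPP13}. We write $\ko$ for connective real $K$-theory and $[X,\kappa]$ for the fundamental class of a spin manifold in $\ko$ or $\KO$.

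\section{Preliminaries: vanishing theorems and minimal models}\label{sec: mmp}

\subsection{Vanishing and duality}
Let $Y$ be a projective variety with dualizing complex $\omega_Y^\bullet$, and write $\BD=R\mathcal Hom(-,\omega_Y^\bullet)$. Grothendieck duality says that $\BD$ commutes with $Rf_*$ for morphisms $f$ of projective varieties.

If $F$ is a coherent sheaf then $\BD F$ has cohomology in degrees $\geq-\dim Y$. If $F$ is torsion-free, then $\BD F$ is concentrated in degree $-\dim Y$ exactly when $F$ is Cohen--Macaulay. A torsion-free Cohen--Macaulay sheaf on a normal variety is reflexive. If $Y$ is normal of dimension $n$ and $\CO(D)$ is Cohen--Macaulay, then
\begin{equation}\label{eq: dual}
\BD\,\CO(D)\simeq\CO(K_Y-D)[n].
\end{equation}

\begin{theorem}[{\cite[Corollary 5.25]{KM98}, \cite[Theorem 1-2-5, Remark 1-2-6]{KMM87}}]\label{thm: KV}
Let $(U,\Delta)$ be a klt pair and $D$ a $\BQ$-Cartier integral Weil divisor on $U$.
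\begin{enumerate}
\item The sheaf $\CO(D)$ is Cohen--Macaulay.
\item If $f\colon U\to Y$ is projective and $D-(K_U+\Delta)$ is $f$-nef and $f$-big, then $R^if_*\CO(D)=0$ for $i>0$.
\end{enumerate}
\end{theorem}

\subsection{Chains}
We now record the output of the minimal model program in the form that we will use.

\begin{definition}\label{def: fanotype}
A surjective morphism $f\colon U\to Y$ of normal projective varieties, with connected fibers, is \emph{of Fano type} if $U$ is $\BQ$-factorial and there is a klt pair $(U,\Delta)$ such that $-(K_U+\Delta)$ is $f$-nef and $f$-big. Bigness is automatic when $f$ is birational.
\end{definition}

\begin{definition}\label{def: chain}
A \emph{chain} from $X$ to $V$ is a diagram
\[X=U_0\to Y_0\leftarrow U_1\to Y_1\leftarrow\cdots\leftarrow U_k\to V\]
of birational morphisms of Fano type, in which the morphisms pointing to the left contract no divisor and every variety admits a klt boundary.
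\end{definition}

Every prime divisor on a variety in a chain is the birational transform of a divisor on $X$. By a theorem of Takayama \cite[Theorem 1.1]{Tak03}, a resolution of a klt pair induces an isomorphism on fundamental groups. Hence so does every morphism in a chain.

\begin{proposition}\label{prop: mmp}
Let $X$ be a projective manifold.
\begin{enumerate}
\item Let $(X,\Delta)$ be klt, with $\Delta$ and $K_X+\Delta$ big, and let
\[V=\mathrm{Proj}\bigoplus_{m}H^0\big(X,\lfloor m(K_X+\Delta)\rfloor\big).\]
Then the birational map $X\dashrightarrow V$ factors as a chain.
\item If $X$ is uniruled, there is a chain from $X$ to a variety $U$ and a morphism of Fano type $U\to Z$ with $\dim Z<\dim X$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), a $(K_X+\Delta)$-minimal model program with scaling terminates \cite[Corollary 1.4.2]{BCHM10} at a $\BQ$-factorial klt pair $(U_k,\Delta_k)$ with $K_{U_k}+\Delta_k$ nef and big. By the basepoint-free theorem this divisor is pulled back from $V$ along a birational morphism. That morphism is of Fano type, and the pushforward of $\Delta_k$ is a klt boundary on $V$. In case (2) we take $\Delta=0$, and the program ends with a Mori fiber space $U_k\to Z$ by \cite[Corollary 1.3.3]{BCHM10}. We then set $U=U_k$.

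It remains to check the intermediate steps. An extremal contraction $f\colon U_i\to Y_i$ is of Fano type, since $-(K_{U_i}+\Delta_i)$ is $f$-ample. If it is divisorial we take $U_{i+1}=Y_i$. Otherwise let $f^+\colon U_{i+1}\to Y_i$ be the flip. Choose an ample divisor $H$ on $Y_i$ such that $f^*H-(K_{U_i}+\Delta_i)$ is ample, and a general effective $\BQ$-divisor $G$ which is $\BQ$-linearly equivalent to it. Then $(U_i,\Delta_i+G)$ is klt and
\[K_{U_i}+\Delta_i+G\sim_\BQ f^*H.\]
The transforms of this pair on $Y_i$ and on $U_{i+1}$ are crepant to it, hence klt. The log canonical divisor of the second one is $\BQ$-linearly equivalent to $(f^+)^*H$. So $f^+$ is of Fano type.
\end{proof}

\section{Preliminaries: Grothendieck--Witt groups and $\KO$-theory}\label{sec: GW}

The material in this section is only needed in Section \ref{sec: KO}.

\subsection{Grothendieck--Witt groups}
Let $\CD$ be a $\BC$-linear triangulated category with a duality $E\mapsto E^*$; ours will all come from dg categories. The group $\GW(\CD)$ is generated by objects with a non-degenerate symmetric form. Orthogonal sums are additive, and a form with Lagrangian $L$ is identified with the hyperbolic form $H(L)$ on $L\oplus L^*$. We use two standard properties, for which we refer to \cite{Wal03a} and \cite[Section 6]{Sch17}.

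\textit{Localization.} If $\CA\subseteq\CD$ is a thick subcategory preserved by the duality, then
\[\GW(\CA)\to\GW(\CD)\to\GW(\CD/\CA)\]
is exact.

\textit{Reduction.} Let $E$ be a symmetric object and $L\to E$ a morphism, and suppose that $\Hom(L,L^*[i])=0$ for all $i$. Let $L^\perp$ be the fiber of $E\simeq E^*\to L^*$. Then $L\to E$ lifts to $L^\perp$, the cone $L^\perp/L$ is symmetric, and
\[[E]=[L^\perp/L]+H(L).\]

For a smooth quasi-projective variety $M$ and a closed subset $S$, let $D^b_S(M)$ be the category of bounded coherent complexes with cohomology supported on $S$. We write $\GW^r_S(M)$ for its Grothendieck--Witt group with respect to forms $E\otimes E\to\CO_M[r]$.

For a projective variety $Y$ and an integer $n$, we write $\GW_n(Y)$ for the Grothendieck--Witt group of $D^b(Y)$ with respect to forms $F\otimes^LF\to\omega_Y^\bullet[-n]$. Grothendieck duality gives functorial pushforwards $f_*\colon\GW_n(U)\to\GW_n(Y)$, see \cite{CH11}. If $i\colon Y\to M$ is an embedding in a projective $m$-fold with a theta characteristic $\theta$, then $F\mapsto i_*F\otimes\theta^{-1}$ defines
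\begin{equation}\label{eq: embed}
i_*\colon\GW_n(Y)\to\GW^{m-n}_Y(M).
\end{equation}

We will often use the following observation. If $\Hom(F,F)=\BC$, then any two non-degenerate forms on $F$ differ by a scalar. Since scalars have square roots, the two forms are isometric.

\subsection{Comparison with topology}
Given a complex of vector bundles $(E,d)$ which is exact away from $S$, a choice of Hermitian metrics produces the odd operator $d+d^*$, and hence a class in $K(M,M\setminus S)$. A symmetric form with values in $\CO_M[r]$ equips this operator with an antilinear symmetry, which refines the class to real $K$-theory. The resulting comparison map is standard; see \cite{Zib11,KSW16}, and \cite{ABS64,Ati71} for the identification of the Koszul complex with the spinor module.

\begin{theorem}\label{thm: comparison}
For smooth quasi-projective $M$ there are homomorphisms
\[c\colon\GW^r_S(M)\to\KO^{2r}(M,M\setminus S)\]
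with the following properties.
\begin{enumerate}
\item They commute with pullbacks, with enlarging the support, and with products.
\item The class $c(H(E))$ is the realification of the class of $E$ in $K^{2r}(M,M\setminus S)$.
\item Let $M$ be the total space of a rank $r$ bundle $N$ on a smooth variety $S$, and let $\lambda$ be a square root of $\det N$. Then $c$ sends the Koszul complex $\Lambda^\bullet N^\vee\otimes\lambda$, with its wedge pairing, to the Thom class of the spin structure on $N$ defined by $\lambda$.
\end{enumerate}
\end{theorem}

The homotopy groups of $\KO$ vanish in degrees $-1,-2,-3$. By the Atiyah--Hirzebruch spectral sequence,
\begin{equation}\label{eq: connective}
\ko_{2n}(Y)\xrightarrow{\ \sim\ }\KO_{2n}(Y)
\end{equation}
for every projective variety $Y$ of dimension $n$.

\subsection{Scalar curvature}
The Yamabe invariant $\CY(M)$ of a closed manifold is the supremum of the Yamabe constants of its conformal classes. It is positive exactly when $M$ has a metric of positive scalar curvature.

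\begin{theorem}\label{thm: surgery}
Let $M$ be a closed connected spin manifold of real dimension $d\geq5$, with fundamental group $\pi$.
\begin{enumerate}
\item Every class in the kernel of $\Omega^{\mathrm{Spin}}_d(B\pi)\to\ko_d(B\pi)$ is represented by a manifold of positive scalar curvature \cite{Sto94,Fuh13}.
\item If $N\to B\pi$ is spin bordant to the classifying map of $M$, then $M$ is obtained from $N$ by surgeries of codimension at least $3$ \cite{GL80,RS01}.
\item In the situation of (2), if $\CY(N)>0$ then $\CY(M)>0$ \cite{GL80}, and if $\CY(N)\leq0$ then $\CY(M)\geq\CY(N)$ \cite{PY99}.
\end{enumerate}
\end{theorem}

\section{Fractional canonical divisors}\label{sec: fractional}

In this section we prove Theorem A. We fix a birational map $X\dashrightarrow X'$, and with it a common function field $\BK$. A \emph{model} is a normal projective variety with function field $\BK$. Prime divisors on different models are identified when they define the same valuation.

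\subsection{Divisors on all models at once}
Fix a non-zero rational $n$-form $\omega$, and put $K_U=\divi_U(\omega)$ for each model $U$.

\begin{definition}\label{def: fractional}
A \emph{fractional canonical divisor of weight $t$} is a collection $D=(D_U)$ of $\BQ$-divisors, one on each model, of the form
\[D_U=tK_U+\tfrac1m\divi_U(g)\]
for some $g\in\BK^\times$ and $m\geq1$. We say that $D$ is \emph{integral on $U$} if $D_U$ has integer coefficients.
\end{definition}

The divisors $D_U$ are compatible with pushforward along birational morphisms. If $D$ is integral on $X$, it is therefore integral on every variety in a chain starting at $X$.

Let $L\in\Pic_t(X)$ and write $L=\CO(D_X)$. Then $m(D_X-tK_X)$ is principal for some $m$, so $D_X$ is part of a fractional canonical divisor $D$. This extension is unique, since a rational function with trivial divisor on $X$ is constant. Changing $D_X$ by $\divi_X(h)$ changes every $D_U$ by $\divi_U(h)$.

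\begin{example}\label{ex: cremona}
The form $dx\wedge dy$ has even divisor on $\BP^1\times\BP^1$. Its pullback by the birational map $(x,y)\mapsto(x,xy)$ is $x\,dx\wedge dy$, which has a simple zero along $x=0$. So a fractional canonical divisor can be integral on one spin model and fail to be integral on another.
\end{example}

\subsection{A big divisor on a common resolution}
The next lemma is used both here and in Section \ref{sec: wall}.

\begin{lemma}\label{lem: resolution}
Suppose that $X$ is not uniruled. Let $W$ be a smooth model with morphisms $p\colon W\to X$ and $p'\colon W\to X'$, and let $A$ be an effective ample divisor on $W$. For small rational $\varepsilon>0$, the divisor $B=K_W+\varepsilon A$ has the following properties.
\begin{enumerate}
\item $B$ is big, and the pairs $(X,\varepsilon p_*A)$ and $(X',\varepsilon p'_*A)$ are klt.
\item The divisor $F=B-p^*p_*B$ is $p$-exceptional and has positive coefficient along every $p$-exceptional prime divisor. The same holds for $F'=B-p'^*p'_*B$ and $p'$.
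\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $K_W$ is pseudo-effective, so $B$ is big. The pairs are klt for small $\varepsilon$ because $X$ and $X'$ are smooth. Finally,
\[F=K_{W/X}-\varepsilon(p^*p_*A-A),\]
and every $p$-exceptional prime divisor has coefficient at least $1$ in $K_{W/X}$.
\end{proof}

By (2), for sufficiently divisible $\ell$ we have
\begin{equation}\label{eq: systems}
|\ell B|=p^*|\ell p_*B|+\ell F=p'^*|\ell p'_*B|+\ell F'.
\end{equation}

\subsection{The correspondence}

\begin{theorem}\label{thm: matching}
Suppose that $X$ is not uniruled and that $\Pic_t(X)$ and $\Pic_t(X')$ are both non-empty. Then a fractional canonical divisor of weight $t$ is integral on $X$ if and only if it is integral on $X'$. The rule $\CO(D_X)\mapsto\CO(D_{X'})$ is a bijection $\Pic_t(X)\to\Pic_t(X')$. For $t=\frac12$ it sends theta characteristics to theta characteristics, and so does its inverse.
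\end{theorem}

\begin{proof}
Let $D$ and $D'$ be fractional canonical divisors of weight $t$, integral on $X$ and on $X'$ respectively. Write
\[D-D'=\tfrac1m\divi(g).\]
Let $R$ be the set of prime divisors $E$, lying on $X$ or on $X'$, such that $m$ does not divide $\ord_E(g)$. This set is finite. A divisor lying on both $X$ and $X'$ is not in $R$, since $D$ and $D'$ both have integer coefficients along it. We claim that $R$ is empty.

Take $W$ and $B$ as in Lemma \ref{lem: resolution}, and fix $\ell$ such that \eqref{eq: systems} holds and $|\ell B|\neq\emptyset$. For a prime divisor $E$ on $W$, put
\[s(E)=\min_{G\in|\ell B|}\ord_E(G).\]
Every element of $R$ is a divisor on $W$. Suppose that $R\neq\emptyset$, and choose $E\in R$ with $s(E)$ minimal. By symmetry we may assume that $E$ lies on $X$. Then it does not lie on $X'$, so it is $p'$-exceptional.

Let $x\in X'$ be the generic point of $p'(E)$. The local ring of $X'$ at $x$ is a unique factorization domain. If no divisor of $X'$ through $x$ belonged to $R$, then $g$ would be a unit at $x$ times an $m$-th power, and $m$ would divide $\ord_E(g)$. Hence some $E'\in R$ lies on $X'$ and contains $x$.

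By \eqref{eq: systems}, every $G\in|\ell B|$ has the form $p'^*G'+\ell F'$ with $G'$ effective. The divisor $G'$ contains $E'$ with multiplicity at least $s(E')$, because $F'$ is exceptional. Since $\ord_E(p'^*E')\geq1$, we get
\[s(E)\geq s(E')+\ell\,\ord_E(F')>s(E').\]
This contradicts the choice of $E$, so $R$ is empty.

It follows that $D-D'$ is integral on both $X$ and $X'$, and therefore so are $D$ and $D'$. This proves the first statement. The bijection is then well defined by the discussion after Definition \ref{def: fractional}. If $2D_X=K_X+\divi_X(g)$, the same identity holds on every model, which gives the last statement.
\end{proof}

\section{Wall-crossing and the invariance of cohomology}\label{sec: wall}

In this section we prove Theorem B. The point is that one vanishing statement covers both sides of every wall. No assumption is made on the sign of the canonical class along the fibers. This matters because we will run a minimal model program for $K_X+\Delta$, while the sheaf we follow is a fraction of $K_X$.

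\subsection{A single contraction}

\begin{proposition}\label{prop: wall}
Let $f\colon U\to Y$ be of Fano type, with $\dim U=n$. Let $D$ be an integral Weil divisor on $U$ with $D\sim_\BQ tK_U$ for some $0<t<1$.
\begin{enumerate}
\item If $f$ is birational, then $Rf_*\CO(D)=\CO(f_*D)$, and this sheaf is Cohen--Macaulay.
\item If $\dim Y<n$, then $Rf_*\CO(D)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta$ be as in Definition \ref{def: fanotype}. Since $U$ is $\BQ$-factorial, the pair $(U,(1-t)\Delta)$ is klt. We have
\[D-\big(K_U+(1-t)\Delta\big)\sim_\BQ-(1-t)(K_U+\Delta),\]
which is $f$-nef and $f$-big. By Theorem \ref{thm: KV}(2), $Rf_*\CO(D)$ is a sheaf. The same argument applies to $K_U-D\sim_\BQ(1-t)K_U$. Theorem \ref{thm: KV}(1), \eqref{eq: dual} and Grothendieck duality now give
\begin{equation}\label{eq: pushdual}
\BD\big(f_*\CO(D)\big)\simeq f_*\CO(K_U-D)[n].
\end{equation}

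Suppose that $f$ is birational. Then \eqref{eq: pushdual} shows that the torsion-free sheaf $f_*\CO(D)$ is Cohen--Macaulay, hence reflexive. It agrees with $\CO(f_*D)$ over the locus where $f$ is an isomorphism. The complement of this locus has codimension at least $2$ in $Y$, so the two sheaves are equal.

Suppose that $\dim Y<n$. The left hand side of \eqref{eq: pushdual} has no cohomology in degree $-n$, so the right hand side is zero. Since $\BD$ is a duality, $f_*\CO(D)=0$.
\end{proof}

\subsection{A common contraction}

\begin{proposition}\label{prop: common}
If $X$ is not uniruled, there is a model $V$ together with a chain of models from $X$ to $V$ and a chain of models from $X'$ to $V$.
\end{proposition}

\begin{proof}
Take $B$ as in Lemma \ref{lem: resolution}, and put $\Delta=\varepsilon p_*A$ and $\Delta'=\varepsilon p'_*A$. These boundaries are big and klt. By \eqref{eq: systems}, the section rings of
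\[K_X+\Delta=p_*B\quad\text{and}\quad K_{X'}+\Delta'=p'_*B\]
agree in sufficiently divisible degrees with that of the big divisor $B$. Their $\mathrm{Proj}$ is therefore the same model $V$, and we apply Proposition \ref{prop: mmp}(1) to both pairs.
\end{proof}

\begin{theorem}\label{thm: cohomology}
Let $0<t<1$ and $L\in\Pic_t(X)$.
\begin{enumerate}
\item Suppose that $X$ is not uniruled and $\Pic_t(X')\neq\emptyset$. If $L'$ corresponds to $L$ under Theorem \ref{thm: matching}, then $H^i(X,L)\simeq H^i(X',L')$ for all $i$.
\item If $X$ is uniruled, then $H^i(X,L)=0$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $L=\CO(D_X)$ for a fractional canonical divisor $D$ of weight $t$. Along any chain starting at $X$, the divisor $D$ is integral. Proposition \ref{prop: wall}(1) applies to each morphism of the chain, so the cohomology of $\CO(D_U)$ is the same for all the varieties $U$ in it.

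For (1), we use the two chains of Proposition \ref{prop: common}. By Theorem \ref{thm: matching}, $D$ is also integral on $X'$, and $L'=\CO(D_{X'})$. Hence
\[H^i(X,L)\simeq H^i(V,\CO(D_V))\simeq H^i(X',L').\]
For (2), we use the chain of Proposition \ref{prop: mmp}(2) and apply Proposition \ref{prop: wall}(2) to the final morphism $U\to Z$.
\end{proof}

Corollary \ref{cor: Ahat} is the case $t=\frac12$. Indeed, the harmonic spinors of the two chiralities are the even and the odd cohomology of $\kappa$, and $\Ah(X)=\chi(X,\kappa)$.

\begin{remark}
Theorem \ref{thm: matching} holds for every $t$, but the range in Theorem \ref{thm: cohomology} cannot be dropped. Let $f$ be the blow-up of a point on a spin threefold. For $t=\frac32$ we have $\widetilde\kappa^{\otimes3}=f^*\kappa^{\otimes3}(3E)$. The only non-zero higher direct image of $\CO(3E)$ is $R^2f_*\CO(3E)\simeq\BC$, so even the Euler characteristic changes.
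\end{remark}

\section{Comparison with other Chern numbers}\label{sec: chern}

We now show that the $\Ah$-genus is the only Chern number gained by restricting to spin manifolds. Note that it vanishes when $n$ is odd.

\begin{theorem}\label{thm: chern}
A rational linear combination of Chern numbers takes the same value on any two birational spin projective $n$-folds if and only if it is a linear combination of $\Td$ and $\Ah$.
\end{theorem}

\begin{proof}
One direction is Corollary \ref{cor: Ahat} together with the birational invariance of $\Td=\chi(\CO)$.

For the converse, let $\Omega$ be the rational complex cobordism ring, graded by complex dimension. Combinations of Chern numbers are the linear forms on $\Omega_n$. A sequence $x_n\in\Omega_n$ freely generates $\Omega$ if the Milnor numbers $s_n(x_n)$ are non-zero. We choose
\[x_1=\BP^1,\qquad x_2=\text{a K3 surface},\qquad x_n=\begin{cases}\BP^n&n\geq3\text{ odd},\\ Q^n&n\geq4\text{ even},\end{cases}\]
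where $Q^n$ is a smooth quadric. The Milnor numbers are $2$, $-48$, $n+1$ and $2(n+2-2^n)$, respectively. All these manifolds are spin.

Let $I\subseteq\Omega$ be spanned by the differences of birational spin projective manifolds. It is an ideal, since the generators are spin. For $n\geq3$ the manifold $x_n$ is rational, so $x_n\equiv x_1^n$ modulo $I$.

To get one more relation, consider $(\BP^1)^3$, $\BP^3$ and a smooth intersection of two quadrics in $\BP^5$. These threefolds are rational and spin, and their Chern numbers $(c_1^3,c_1c_2,c_3)$ are
\[(48,24,8),\qquad(64,24,4),\qquad(32,24,0).\]
Their differences span the hyperplane $c_1c_2=0$, which is the kernel of $\Td$ on $\Omega_3$. Since $\Td(x_2)=2$, we obtain $x_1x_2\equiv2x_1^3$ modulo $I$.

Therefore $\Omega_n/I_n$ is spanned by $x_1^n$ for $n$ odd, and by $x_1^n$ and $x_2^{n/2}$ for $n$ even. We have $\Td(x_1^n)=1$, $\Ah(x_1^n)=0$ and $\Ah(x_2^{n/2})=2^{n/2}$. Hence $\Td$ and $\Ah$ span the dual of $\Omega_n/I_n$.
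\end{proof}

\section{From coherent duality to $\KO$-homology}\label{sec: KO}

So far we have only used the cohomology of the sheaves $\CO(D_U)$. To prove Theorem D we need to attach to them classes in the real $K$-homology of the singular varieties $U$. We do this with a real version of the construction of Baum--Fulton--MacPherson \cite{BFM79}, for which we include a proof.

\subsection{The Riemann--Roch morphism}
Let $Y$ be a projective variety, and embed it in a projective $m$-fold $M$ with a theta characteristic. Combining \eqref{eq: embed}, Theorem \ref{thm: comparison} and Poincar\'e duality on $M$, we get
\[\tau_M\colon\GW_n(Y)\to\GW_Y^{m-n}(M)\to\KO^{2m-2n}(M,M\setminus Y)\simeq\KO_{2n}(Y).\]
We define $\tau=\tau_M$ for $M$ a projective space of odd dimension.

\begin{theorem}\label{thm: RR}
The morphism $\tau$ is independent of the embedding and commutes with pushforward along morphisms of projective varieties. If $X$ is a projective $n$-fold with theta characteristic $\kappa$, regarded as an element of $\GW_n(X)$, then $\tau(\kappa)=[X,\kappa]$.
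\end{theorem}

\subsection{Proof of Theorem \ref{thm: RR}}
Let $P=\BP^{2k+1}$, with theta characteristic $\CO(-k-1)$. Let $M$ be a projective manifold, $S\subseteq M$ a closed subset, and $q\colon P\times M\to M$ the projection. The functor
\[\Phi(E)=Rq_*\big(E\otimes\CO(-k-1)\big)\]
from $\CD=D^b_{P\times S}(P\times M)$ to $D^b_S(M)$ is compatible with the dualities. It induces
\[q_*\colon\GW^{r+2k+1}_{P\times S}(P\times M)\to\GW^r_S(M).\]
Let $q_!$ be the Gysin map in $\KO$-theory given by the spin structure of $P$. The first two steps prove that
\begin{equation}\label{eq: projection}
c\circ q_*=q_!\circ c.
\end{equation}

\textit{Step 1: Generators.} We follow Walter's computation for projective bundles \cite{Wal03b}. For $0\leq j\leq k$, let $\CA_j\subseteq\CD$ be generated by the objects $\CO(i)\boxtimes G$ with $|i|\leq j$ and $G\in D^b_S(M)$. These subcategories are preserved by the duality.

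By Beilinson's decomposition, $\CD$ is generated by $\CA_k$ and the objects $\CO(k+1)\boxtimes G$. The functor $\Phi$ kills $\CA_k$, and $G\mapsto\CO(k+1)\boxtimes G$ is a fully faithful left adjoint to it. Hence $\Phi$ identifies $\CD/\CA_k$ with $D^b_S(M)$.

Let $\delta$ be the class of the skyscraper sheaf at a point of $P$, with its form with values in $\CO_P[2k+1]$. Then $q_*(\delta\times y)=y$ for all $y$. By localization, any class $x$ differs from $\delta\times q_*x$ by a class coming from $\GW(\CA_k)$.

Now let $E\in\CA_j$ be symmetric, with $j\geq1$. There is a triangle $L\to E\to E''$ with $L=\CO(j)\boxtimes G$ and with $E''$ generated by the twists $-j\leq i\leq j-1$. Since $H^*(P,\CO(-2j))=0$, reduction applies to $L$. The object $L^\perp/L$ is generated by the twists $-j\leq i\leq j-1$, being the fiber of $E''\to L^*$. It is self-dual, so it lies in $\CA_{j-1}$. By induction, $\GW^{r+2k+1}_{P\times S}(P\times M)$ is generated by the classes
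\[\delta\times y,\qquad H(\CO(j)\boxtimes G)\ \ (1\leq j\leq k),\qquad q^*z.\]

\textit{Step 2: The projection formula.} We check \eqref{eq: projection} on these generators. By Theorem \ref{thm: comparison}(3), applied in an affine chart, $c(\delta)$ is the Thom class of a point of $P$. So both sides of \eqref{eq: projection} send $\delta\times y$ to $c(y)$.

The other generators come from $\CA_k$, so $q_*$ kills them. The Gysin map commutes with realification, and in complex $K$-theory it sends $\CO(j)\boxtimes G$ to
\[\chi\big(P,\CO(j-k-1)\big)\cdot[G]=0.\]
By Theorem \ref{thm: comparison}(2), $q_!c$ kills the hyperbolic generators. Finally, $q_!c(q^*z)$ is the product of $c(z)$ with the $\KO$-valued index of $P$. This index vanishes because $P$ has positive scalar curvature \cite{Hit74}.

\textit{Step 3: Functoriality.} Let $f\colon U\to Y$ be a morphism. Choose embeddings $U\subseteq P$ and $Y\subseteq P'$ in projective spaces of odd dimension, and embed $U$ in $P\times P'$ by the graph of $f$. Under Poincar\'e duality, the Gysin maps of the two projections become pushforwards in $\KO$-homology. Applying \eqref{eq: projection} to the projection to $P'$, with $S=Y$, gives
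\[f_*\circ\tau_{P\times P'}=\tau_{P'}\circ f_*.\]
Applying it to the projection to $P$, with $S=U$, gives $\tau_{P\times P'}=\tau_P$. Thus $f_*\circ\tau_P=\tau_{P'}\circ f_*$. The case $f=\mathrm{id}$ shows the independence of the embedding.

\textit{Step 4: Normalization.} Let $X\subseteq P$ be smooth of codimension $r$, with normal bundle $N$, and let $\theta$ be the theta characteristic of $P$. Then $\lambda=\kappa\otimes\theta^{-1}|_X$ is a square root of $\det N$. We must show that $c(i_*\kappa)$ is the Thom class of $(N,\lambda)$.

Let $\widetilde P\to\BA^1$ be the deformation to the normal cone. It contains $X\times\BA^1$, its fiber over $1$ is $P$, and its fiber over $0$ is the total space of $N$. The exceptional divisor of $\widetilde P\to P\times\BA^1$ is the fiber over $0$, which is principal. So the pullback of $\theta$ is a theta characteristic on $\widetilde P$.

The pushforward of $\lambda\boxtimes\CO_{\BA^1}$ to $\widetilde P$ carries a symmetric form with values in $\CO[r]$. Its image under $c$ is the Thom class of $X\times\BA^1$ multiplied by some $v\in\KO^0(X\times\BA^1)=\KO^0(X)$. On each fiber the sheaf restricts to the pushforward of $\lambda$, whose form is unique up to isometry. Over $0$ it is resolved by the Koszul complex, so $v=1$ by Theorem \ref{thm: comparison}(3). Restricting to the fiber over $1$ finishes the proof.\qed

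\subsection{Invariance of the fundamental class}

\begin{theorem}\label{thm: ko}
Suppose that $X$ and $X'$ are spin and not uniruled, and let $\kappa,\kappa'$ be corresponding theta characteristics. Then $u_*[X,\kappa]=u'_*[X',\kappa']$ in $\ko_{2n}(B\pi)$.
\end{theorem}

\begin{proof}
There is a rational $n$-form $\eta$ such that $D=\frac12\divi(\eta)$ satisfies $\kappa=\CO(D_X)$ and $\kappa'=\CO(D_{X'})$. Consider the two chains of Proposition \ref{prop: common}. For every variety $Y$ in either chain, $D_Y$ is integral, and $\CO(D_Y)$ is Cohen--Macaulay by Theorem \ref{thm: KV}(1) and Proposition \ref{prop: wall}(1). By \eqref{eq: dual}, the symmetric pairing $(a,b)\mapsto ab\,\eta$ is non-degenerate in the derived category. So it defines a class $\kappa_Y\in\GW_n(Y)$.

Let $f\colon U\to Y$ be a morphism in one of the chains. Then $Rf_*\CO(D_U)=\CO(D_Y)$ by Proposition \ref{prop: wall}(1). This sheaf has only scalar endomorphisms, so $f_*\kappa_U=\kappa_Y$. By Theorem \ref{thm: RR} and \eqref{eq: connective},
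\[f_*\tau(\kappa_U)=\tau(\kappa_Y)\quad\text{in }\ko_{2n}(Y).\]

All the morphisms in the chains induce isomorphisms on fundamental groups. They are compatible with the identification $\pi_1(X)=\pi_1(X')$, as one sees on a smooth model dominating all the varieties. Hence the classifying maps to $B\pi$ commute with these morphisms up to homotopy, and all the classes $\tau(\kappa_Y)$ have the same image in $\ko_{2n}(B\pi)$. At the two ends they are $[X,\kappa]$ and $[X',\kappa']$, by Theorem \ref{thm: RR}.
\end{proof}

\subsection{The Yamabe invariant}

\begin{corollary}\label{cor: yamabe}
Suppose that $X$ and $X'$ are spin and not uniruled. Then $\CY(X)>0$ if and only if $\CY(X')>0$, and otherwise $\CY(X)=\CY(X')$.
\end{corollary}

\begin{proof}
If $n\leq2$, then $X$ and $X'$ are minimal and hence isomorphic. Let $n\geq3$. By Theorems \ref{thm: ko} and \ref{thm: surgery}(1), $X$ is spin bordant over $B\pi$ to $X'\sqcup N$, where $N$ has positive scalar curvature. If $\CY(X')>0$, then $\CY(X)>0$ by Theorem \ref{thm: surgery}(3). If $\CY(X')\leq0$, then $\CY(X'\sqcup N)=\CY(X')$, see \cite{PY99}, and the same theorem gives $\CY(X)\geq\CY(X')$. Exchanging $X$ and $X'$ gives the result.
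\end{proof}

\begin{corollary}\label{cor: volume}
Conjecture \ref{conj: yamabe} holds if $X$ is spin and birational to a projective manifold $X_0$ with $K_{X_0}$ nef.
\end{corollary}

\begin{proof}
By the negativity lemma \cite[Lemma 3.39]{KM98}, every prime divisor of $X_0$ lies on $X$. So a form with even divisor on $X$ has even divisor on $X_0$, and $X_0$ is spin. By Corollary \ref{cor: yamabe} it suffices to treat $X_0$, where the following argument is well known.

Let $A$ be ample and $\varepsilon>0$. By the Aubin--Yau theorem, the class $2\pi c_1(K_{X_0}+\varepsilon A)$ contains a K\"ahler metric $g$ with $\mathrm{Ric}(g)\geq-g$. Its scalar curvature is at least $-2n$ and its volume is $(2\pi)^n(K_{X_0}+\varepsilon A)^n/n!$. By H\"older's inequality, its Yamabe constant is at least $-2n\,\vol(g)^{1/n}$. We let $\varepsilon\to0$ and use $K_{X_0}^n=\vol(K_X)$.
\end{proof}

\end{document}
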